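# On the undecidability of long cheap talk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the outcomes of unmediated communication between an informed sender and an uninformed receiver are not computable. Aumann and Hart described the equilibria of such *long cheap talk* geometrically, with no bound on the length of the conversation. We construct a single finite game for which it is undecidable, given the prior, whether the sender can gain from talking. Her best equilibrium payoff cannot even be approximated. The same holds for conversations of finite but unspecified length, and for undiscounted two-player repeated games with lack of information on one side. The proof stores counters in beliefs under which two events are independent. The quadratic inequality that expresses probability raising then detects every attempt to blend different computations.

## 1 Introduction

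Decisions are often taken by one party on the basis of facts known only to another. If the informed party can make only free and unverifiable statements, the exchange is called *cheap talk* [6]. A conversation of several rounds can achieve outcomes that no single message achieves [8,10]. One would therefore like to compute, for a given finite game, what can be achieved by talking for as long as the players wish.

Hart [9] characterized the equilibrium payoffs of repeated games with lack of information on one side, and Aumann and Hart [2] did the same for cheap talk. Both results track the receiver's belief together with the payoffs promised to the possible types of the sender. This pair evolves by two kinds of steps:

**(P1)** A *signal* of the sender splits the belief and leaves the promised payoffs unchanged.

**(P2)** A jointly controlled *lottery* splits the promised payoffs and leaves the belief unchanged.

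Since the number of steps is unbounded, the characterization is not an algorithm. As far as we know, it has remained open whether an algorithm exists. We prove that none does.

Our encoding is related to the work of Baier, Funke, Piribauer and Ziemek on causality in Markov decision processes [5]. They summarize a behavior by the probabilities of true and false positives and negatives. The statement that a cause raises the probability of an effect then becomes a quadratic inequality in these numbers. They also observe that randomizing between two behaviors can change whether the inequality holds.

A similar sensitivity to randomization appears in our proof. The obstacle to simulating a machine by a conversation is that signals form arbitrary convex combinations of beliefs. We encode each counter configuration by a distribution under which two equally likely events are independent. Every proper mixture of such distributions is probability-raising, so it is not a code.

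**Table 1.** Deciding whether the sender can obtain a positive payoff

| Form of communication | Status |
|---|---|
| through a mediator | linear programming (see [7]) |
| a given finite number of rounds | decidable in real arithmetic |
| some finite number of rounds | undecidable (Corollary 15) |
| unboundedly many rounds | not recursively enumerable (Corollary 15) |
| undiscounted repeated game | not recursively enumerable (Theorem 16) |

**Contributions.** We introduce programs over convex sets of distributions and show that they simulate counter machines (Section 3). We translate these programs into sender-receiver games, obtaining a fixed game in which the sender's best equilibrium payoff is either 0 or at least 4, with the two cases not separable by an algorithm (Section 4). We then derive consequences for the length of conversations, for repeated games and for bi-convex hulls (Section 5). Table 1 gives an overview. Proofs that are only sketched in the main text are given in full in the appendix.

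## 2 Preliminaries

A *sender-receiver game* $\Gamma=(K,J,A,B)$ consists of finite sets $K$ of types and $J$ of actions, and of payoff vectors $A(j),B(j)\in\mathbb Q^K$ for $j\in J$. If the type is $k$ and the receiver plays $j$, the sender gets $A^k(j)$ and the receiver gets $B^k(j)$. Payoffs extend linearly to mixed actions. A *belief* is a distribution $p\in\Delta(K)$. It is *interior* if all its entries are positive. A mixed action $y$ is a *best reply* to $p$ if it maximizes $p\cdot B(y)$.

Fix a finite set of at least two messages. For an interior prior $p$ and $T\in\mathbb N\cup\{\infty\}$, the game $\Gamma_T(p)$ proceeds as follows. The type is drawn from $p$ and shown to the sender. In each of $T$ rounds, both players simultaneously send a message. The receiver then chooses an action as a measurable, possibly randomized, function of the transcript.

Equilibrium means Nash equilibrium. The *payoff vector* $a\in\mathbb R^K$ of an equilibrium lists the expected payoffs of the sender's types. Every equilibrium of $\Gamma_T(p)$ extends to one of $\Gamma_\infty(p)$, in which messages after round $T$ are constant and ignored.

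A *dimartingale* is a finitely branching infinite tree with positive transition probabilities and bounded labels in $\mathbb R^m\times\mathbb R^{m'}$, subject to two conditions:

- Each label is the mean of the labels of its children.
- At each vertex, either all children have the same first component (a *signal*) or all have the same second component (a *lottery*).

The labels $z_0,z_1,\dots$ along a random path converge almost surely to a limit $z_\infty$. The *di-span* $\operatorname{dsp}(G)$ of a set $G$ consists of the root labels of the dimartingales with $z_\infty\in G$ almost surely. We use three standard facts (cf. [1]).

**(D1)** The set $\operatorname{dsp}(G)$ contains $G$ and every label of such a dimartingale. Its sections, obtained by fixing either component, are convex.

**(D2)** If $f$ is affine in each component separately, then $f(z_t)$ is a bounded martingale. Hence $\mathrm E f(z_\tau)=f(z_0)$ for every stopping time $\tau\le\infty$. In particular, $f\ge0$ on $G$ implies $f\ge0$ on $\operatorname{dsp}(G)$, and likewise for $f=0$.

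**(D3)** If a bounded random vector takes its values in a convex subset of $\mathbb R^m$, closed or not, then its mean lies in that set.

Let $G_\Gamma$ be the set of pairs $(a,p)$ for which some best reply $y$ to $p$ satisfies $a\ge A(y)$, with $a^k=A^k(y)$ whenever $p^k>0$.

**Theorem 1 (Aumann and Hart [2]).** *For interior $p$, a vector $a$ is the payoff vector of an equilibrium of $\Gamma_\infty(p)$ if and only if $(a,p)\in\operatorname{dsp}(G_\Gamma)$.*

The original statement makes the two kinds of steps alternate, which can be arranged by inserting idle steps. It also carries the receiver's payoff as a third component. That component may change in both kinds of steps, so we omit it.

We also use deterministic machines with two counters, named $2$ and $3$. An instruction increments a counter, tests a counter for zero and decrements it if it is positive, accepts, or rejects. Let $\mathit{Acc}$ and $\mathit{Rej}$ be disjoint recursively enumerable sets that no decidable set separates. By Minsky's theorem [14], there is a machine $\mathcal M$ which, started at its instruction $l_0$ with counter values $(2^n,0)$, accepts if $n\in\mathit{Acc}$, rejects if $n\in\mathit{Rej}$, and otherwise runs forever. We fix this machine.

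## 3 Probability-raising registers and programs

**Definition 2 (Register).** A *register* is a pair $u=(x,y)$ describing two events $C,E$ with $\Pr(C)=\Pr(E)=x$ and $\Pr(C\wedge E)=y$. Its four outcome probabilities are
$$\mathsf{tp}=y,\qquad \mathsf{fp}=\mathsf{fn}=x-y,\qquad \mathsf{tn}=1-2x+y .$$
The registers form the triangle $D\subseteq[0,1]^2$ on which these numbers are non-negative. For every $u\in\mathbb R^2$ we put
$$\operatorname{raise}(u)=\mathsf{tp}\cdot\mathsf{tn}-\mathsf{fp}\cdot\mathsf{fn}=y-x^2 .$$

For $x>0$, we have $\operatorname{raise}(u)>0$ exactly if $\Pr(E\mid C)>\Pr(E)$. This is inequality (GPR-1) of [5]. The registers with independent events are $\iota(s)=(s,s^2)$ for $s\in[0,1]$.

### 3.1 Mixtures of registers

For $\alpha>0$ let $S_\alpha(x,y)=(\alpha x,\alpha^2y)$. This map is linear, and
$$S_\alpha\iota(s)=\iota(\alpha s),\qquad \operatorname{raise}(S_\alpha u)=\alpha^2\operatorname{raise}(u).$$

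**Lemma 3 (Mixing raises probabilities).** *Let $u=(x,y)$ be a convex combination of points $u_i=(x_i,y_i)$ with positive weights $\lambda_i$. Then*
$$\operatorname{raise}(u)=\sum_i\lambda_i\operatorname{raise}(u_i)+\sum_i\lambda_i(x_i-x)^2 .$$
*In particular, $\operatorname{raise}$ is concave. If $u=\iota(s)$ and $\operatorname{raise}(u_i)\ge0$ for all $i$, then $u_i=\iota(s)$ for all $i$.*

*Proof.* The identity follows from $\sum_i\lambda_i(x_i-x)^2=\sum_i\lambda_ix_i^2-x^2$. In the last case the left side is zero and every term on the right is non-negative, so every term vanishes. ∎

**Example 4.** The even mixture of $\iota(\frac14)$ and $\iota(\frac34)$ is $(\frac12,\frac5{16})$. The events are independent in both components, but in the mixture $\Pr(E\mid C)=\frac58>\frac12=\Pr(E)$. ◁

### 3.2 Programs that simulate counter machines

**Definition 5 (Program).** A *program* is a finite set $V$ of nodes, each with a finite, possibly empty, set of rules. A *rule* $\rho$ consists of a non-empty rational polytope $D_\rho\subseteq D$ and a list of $k_\rho\le2$ *calls* $(r,\alpha)$, where $r\in V$ and $\alpha\in\mathbb Q_{>0}$.

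Let $(Z_q)_{q\in V}$ be a family of convex subsets of $\mathbb R^2$. A point $u$ *passes* $\rho$ if $u\in D_\rho$ and $S_\alpha u\in Z_r$ for every call $(r,\alpha)$ of $\rho$. The family is *consistent* if, for every node $q$,
$$Z_q\subseteq\operatorname{conv}\{u: u\text{ passes some rule of }q\}.$$

A *derivation* of $(q,s)$ is a finite or infinite tree with root $(q,s)$. Each vertex $(q',s')$ carries a rule $\rho$ of $q'$ with $\iota(s')\in D_\rho$, and has one child $(r,\alpha s')$ for each call $(r,\alpha)$ of $\rho$.

Consistent families may use mixtures, whereas derivations may not. For the following program, mixtures bring no advantage.

The *code* of counter values $(c_2,c_3)$ is $s=2^{-c_2}3^{-c_3}$. For each non-empty $F\subseteq\{2,3\}$ there is a node $\mathsf{test}_F$. It has one *base rule*, with polytope $\{\iota(1)\}$ and no calls. For each $\alpha\in F$ it has a further rule with polytope $D$ and the single call $(\mathsf{test}_F,\alpha)$.

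In addition, every instruction of $\mathcal M$ is a node. Its rules have polytope $D$ and the calls below, where $i\in\{2,3\}$ is a counter and $i'$ is the other counter.

| Instruction | Rules |
|---|---|
| increment $i$, go to $l$ | one rule, with calls $(l,1/i)$ and $(\mathsf{test}_{\{2,3\}},1)$ |
| if counter $i$ is zero go to $l$, else decrement it and go to $l'$ | one rule with calls $(l,1)$ and $(\mathsf{test}_{\{i'\}},1)$; one rule with calls $(l',i)$ and $(\mathsf{test}_{\{2,3\}},i)$ |
| accept | one rule, with call $(\mathsf{test}_{\{2,3\}},1)$ |
| reject | no rule |

**Lemma 6 (Simulation).** *Consider the run of $\mathcal M$ from $l_0$ with counter values of code $s$.*

*(a) If the run does not reject, then $(l_0,s)$ has a derivation. If it accepts, the derivation is finite.*

*(b) If $\iota(s)\in Z_{l_0}$ for some consistent family, then the run does not reject.*

*Proof.* (a) If $1/s'$ is a product of elements of $F$, then $(\mathsf{test}_F,s')$ has a finite derivation that removes one factor at a time. Follow the run, use at each instruction the rule matching the step taken, and attach these finite derivations.

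(b) Consistency implies $Z_q\subseteq D$ for all $q$. Fix $F$, and let $\mu$ be the supremum of $0$ and the values $-\operatorname{raise}(u)$ for $u\in Z_{\mathsf{test}_F}$. It is finite. Every point passing a rule of $\mathsf{test}_F$ satisfies $-\operatorname{raise}(u)\le\mu/4$, because the factors in $F$ are at least 2. Concavity and consistency give $\mu\le\mu/4$. Thus $\operatorname{raise}\ge0$ on $Z_{\mathsf{test}_F}$.

Every rule is a base rule or calls a test node. Hence $\operatorname{raise}(u)\ge0$ for every $u$ that passes any rule. Lemma 3 now yields:
$$\text{if }\iota(s')\in Z_q,\text{ then }\iota(s')\text{ itself passes a rule of }q.\tag{$*$}$$

Suppose $\iota(s')\in Z_{\mathsf{test}_F}$ and $s'>0$. By $(*)$, either $s'=1$ or $\iota(\alpha s')\in Z_{\mathsf{test}_F}$ for some $\alpha\in F$. The argument of $\iota$ at least doubles and cannot exceed 1, so repeating this reaches 1. Therefore $1/s'$ is a product of elements of $F$.

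It follows that a code can pass the first rule of a zero test only if counter $i$ is zero, and the second only if counter $i$ is positive. By $(*)$ and induction, $\iota(s')\in Z_l$ for every configuration of the run, where $l$ is its instruction and $s'$ its code. Since $Z_l=\varnothing$ for a rejecting instruction, the run does not reject. ∎

### 3.3 Related work

Jointly controlled lotteries go back to Aumann, Maschler and Stearns [3]. The geometry of dimartingales is developed in [1]. Forges [8] and Aumann and Hart [2] give games that need several, or unboundedly many, rounds. Our conversations share the staircase shape of such examples, in which each step may end the talk.

The closest algorithmic work we know is by Babichenko, Talgam-Cohen, Xu and Zabarnyi [4]. For a single message, they prove that approximating the sender-optimal equilibrium is NP-hard, and that a constant number of types admits an efficient algorithm. In our result the whole game, including the number of types, is fixed. Undecidability of equilibrium problems is known for multiplayer stochastic games on graphs [17]. In cheap talk there is no such graph, since every message is always available and none affects payoffs directly.

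The quadratic inequality and its sensitivity to randomization also appear in [5], although no theorem of [5] is needed. Several ingredients come from elsewhere. Lemma 3 is a special case of the calculation behind Reichenbach's common cause principle [16]. Monniaux [15] neutralizes convex hulls in a counter machine simulation by placing configurations on a parabola. He enforces this with a quadratic guard, whereas our test nodes use only linear data. Lemma 11 below is a version of the rectangle property of communication protocols [11].

## 4 Undecidability of long cheap talk

The whole section serves to prove the following theorem.

**Theorem 7.** *There are a sender-receiver game $\Gamma$, with all sender payoffs in $\{0,3,4,5,6\}$, and a computable sequence of interior rational priors $p_0,p_1,\dots$ with these properties.*

*(a) If $n\notin\mathit{Rej}$, then $\Gamma_\infty(p_n)$ has an equilibrium in which every type gets at least 4.*

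*(b) If $n\in\mathit{Acc}$, then $\Gamma_T(p_n)$ has such an equilibrium for some finite $T$.*

*(c) If $n\in\mathit{Rej}$, then every type gets 0 in every equilibrium of $\Gamma_T(p_n)$, for every $T\le\infty$.*

*For every $n$, all types get 0 in every equilibrium of the game $\Gamma_0(p_n)$ without communication.*

### 4.1 Constructing the game

Write $q\to r$ if a rule of $q$ calls $r$, and put $N(q)=\{q\}\cup\{r:q\to r\}$. We modify the program of Section 3.2 so that it has three properties.

**(A1)** The calls in the rules of a node $q$ go to pairwise distinct nodes, all different from $q$.

**(A2)** If $q\ne q'$, then $|N(q)\cap N(q')|\le1$.

**(A3)** There is a node $q_0$ whose only rule $\rho_0$ has polytope $D$ and a single call $(q_1,1)$. Lemma 6 holds with $q_1$ in place of $l_0$.

*Justification of (A1)–(A3).* Add a node $q_0$ with one rule, having polytope $D$ and the call $(l_0,1)$. Then replace every call $(r,\alpha)$, including this one, by $(f,\alpha)$. Here $f$ and $g$ are two fresh nodes for that call. Each has one rule with polytope $D$, the call of $f$ being $(g,1)$ and the call of $g$ being $(r,1)$. This gives (A1).

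The sets $N(q)$ of the non-fresh nodes are pairwise disjoint. The node $g$ occurs only in $N(f)=\{f,g\}$ and $N(g)=\{g,r\}$, and these sets share only $g$. This gives (A2).

Derivations extend through the fresh nodes. Conversely, a consistent family satisfies $Z_f\subseteq Z_g\subseteq Z_r$ by convexity. So it restricts to a consistent family of the old program, and $Z_{q_1}\subseteq Z_{l_0}$. This gives (A3).

**Types.** Let $K=V\times\{0,1,2\}$. For $b\in\mathbb R^K$, the three entries indexed by $(r,\cdot)$ form *block* $r$. Their sum is the *mass* $w_r(b)$.

For $u\in\mathbb R^2$, let $[r,u]\in\mathbb R^K$ have the entries $(\mathsf{tn},\mathsf{fp}+\mathsf{fn},\mathsf{tp})$ of Definition 2 in block $r$, and zero elsewhere. The map $u\mapsto[r,u]$ is an affine bijection onto the vectors of total mass 1 that vanish outside block $r$. We say that these vectors lie *in block* $r$. A vector with at least two non-zero blocks is *spread*.

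**Offers.** Let $e_q$ be the unit vectors of $\mathbb R^V$. An *offer* $o$ has a *promise* $d(o)\in\mathbb R^V$ and a *cell* $C_o\subseteq\mathbb R^K$. There are two kinds.

- Every rule $\rho$ of a node $q$ is an offer, with $d(\rho)=e_q$ and $C_\rho=\{c_\rho(u):u\in D_\rho\}$, where
$$c_\rho(u)=(k_\rho+1)\,[q,u]-\sum_{(r,\alpha)\text{ call of }\rho}[r,S_\alpha u].$$
- Every edge $q\to r$ is an offer, with promise $2e_q-e_r$ and cell $\{[r,u]:u\in D\}$.

Cells are rational polytopes. All promises and all points of cells have coordinate sum 1. Points of cells may have negative entries, so we turn them into beliefs by the affine map
$$\pi(b)=\frac{1-\varepsilon}{|K|}\,\mathbf 1+\varepsilon b .$$
We fix a rational $\varepsilon\in(0,1)$ so small that $\pi$ maps every cell into the interior of $\Delta(K)$. It also maps $\Delta(K)$ into the interior.

**Actions and payoffs.** Choose $\ell_1,\dots,\ell_h\in\mathbb Q^K$ and index sets $I_o$ such that
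$$\pi(C_o)=\{p\in\Delta(K):\ell_i\cdot p\ge0\text{ for all }i\in I_o\}.$$
An action is a pair $(\sigma,o)$, where $\sigma\in\{-1,1\}^h$ and $o$ is an offer or the symbol $\bot$ (*decline*). If $o$ is an offer, we require $\sigma_i=1$ for all $i\in I_o$. The payoffs are
$$B(\sigma,o)=\sum_i\sigma_i\ell_i,\qquad A^{(q,i)}(\sigma,o)=\begin{cases}4+d_q(o)&\text{if $o$ is an offer,}\\0&\text{if }o=\bot.\end{cases}$$

An action is a best reply to $p$ exactly if $\sigma_i\,\ell_i\cdot p=|\ell_i\cdot p|$ for all $i$. Consequently:

**(B)** Declining is part of some best reply to every belief. An offer $o$ is part of some best reply to $p$ if and only if $p\in\pi(C_o)$.

**Priors.** For $s\in[0,1]$ let
$$b_s=\tfrac12[q_0,\iota(s)]+\tfrac12[q_1,\iota(s)].$$
We put $s_n=2^{-2^n}$, the code of $(2^n,0)$, and $p_n=\pi(b_{s_n})$.

### 4.2 From derivations to equilibria

We write states of a conversation as pairs $(d,b)$. Such a pair stands for the promised payoffs $a^{(q,i)}=4+d_q$ and the belief $\pi(b)$.

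**Example 8 (Executing one call).** Let $\rho$ be a rule of $q$ with the single call $(r,\alpha)$. From $(e_q,[q,u])$, a signal leads with equal probabilities to $(e_q,c_\rho(u))$ and $(e_q,[r,S_\alpha u])$. In the first case the receiver plays the offer $\rho$. In the second case a fair lottery splits $e_q$ into $2e_q-e_r$ and $e_r$. Either the receiver then plays the edge offer, or the conversation continues from $(e_r,[r,S_\alpha u])$. ◁

**Lemma 9.** *If $(q_1,s)$ has a derivation, then $\Gamma_\infty(\pi(b_s))$ has an equilibrium in which every type gets at least 4. If the derivation is finite, finitely many rounds suffice.*

*Proof sketch.* Start at $(e_{q_0},b_s)$ with the signal
$$b_s=\tfrac14c_{\rho_0}(\iota(s))+\tfrac34[q_1,\iota(s)].$$
Then execute the rules of the derivation as in Example 8. The sender's expected payoff does not depend on her strategy, and the receiver always ends with a best reply. See Appendix A.1. ∎

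### 4.3 From equilibria to consistent families

Define
$$G^\circ=\bigl\{(d,b):d\in\operatorname{conv}\{d(o):b\in C_o\}\bigr\},\qquad H=\operatorname{dsp}(G^\circ).$$
The set $H$ describes conversations after which the receiver never declines. On $H$, both components have coordinate sum 1.

**Lemma 10 (Conditioning on an offer).** *If $(a,\pi(b))\in\operatorname{dsp}(G_\Gamma)$, the belief $\pi(b)$ is interior and $a\neq0$, then $(d,b)\in H$ for some $d$.*

*Proof sketch.* The probability of an eventual offer is a linear function of the promised payoffs, so signals do not change it. Conditioning on an offer therefore preserves the dimartingale structure. See Appendix A.2. ∎

It remains to show that $H$ allows nothing beyond the intended steps and convex combinations. We put
$$Z_q=\{u\in\mathbb R^2:(e_q,[q,u])\in H\},$$
which is convex by (D1). In the proofs below, $(d_t,b_t)$ is a dimartingale that starts at the given point of $H$ and has its limit in $G^\circ$. Statements about limits hold almost surely.

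**Lemma 11 (Rectangles).** *Let $(d,b)\in H$. If $d_q\ne0$ and block $r$ of $b$ is non-zero, then $r\in N(q)$. Hence:*

*(R1) If $b$ is spread, then $d$ is a unit vector, and it is determined by $b$.*

*(R2) If $d$ is not a unit vector, then $b$ lies in a single block, and this block is determined by $d$.*

*Proof.* Let $r\notin N(q)$ and $i\in\{0,1,2\}$. The bilinear function $d_q\,b^{(r,i)}$ vanishes on $\{d(o)\}\times C_o$ for every offer $o$, by inspection. So it vanishes on $G^\circ$ and, by (D2), on $H$.

By (A2), two distinct blocks belong to $N(q)$ for at most one $q$. Likewise, two distinct sets $N(q)$ and $N(q')$ share at most one block. As $d$ and $b$ have coordinate sum 1, (R1) and (R2) follow. ∎

The cell of a rule with calls contains only spread vectors. All other cells lie in a single block. Together with (R1), this describes the points $(d,b)\in G^\circ$:

**(G1)** If $b$ is spread, then $d=e_q$ and $b\in C_\rho$ for some node $q$ and some rule $\rho$ of $q$.

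**(G2)** If $b=[r,u]$, then $d$ is a convex combination of vectors $2e_q-e_r$ with $q\to r$ and of $e_r$. The vector $e_r$ is available only if $b\in C_\rho$ for a rule $\rho$ of $r$ without calls. In that case $u\in Z_r$.

The next lemma will prevent conversations from following an edge backwards.

**Lemma 12 (One-way constraints).**

*(a) If $(d,[r,u])\in H$, then $d_q\ge0$ for all $q\neq r$.*

*(b) If $(e_q,b)\in H$ and $q\to r$, then $w_r(b)\le1$. Equality holds only if $b$ lies in block $r$.*

*Proof.* (a) Let $\tau$ be the first time at which $d_t$ is a unit vector. Up to and including time $\tau$, the vector $b_t$ lies in block $r$: lotteries do not change it, and signals before $\tau$ keep it there by (R2). If $\tau<\infty$, then $d_\tau\ge0$. If $\tau=\infty$, then (G2) shows that the coordinates of $d_\tau$ other than $r$ are non-negative. Take expectations.

(b) Let $\tau$ be the first time at which $b_t$ lies in a single block. Up to and including time $\tau$ we have $d_t=e_q$: signals do not change it, and lotteries before $\tau$ preserve it by (R1). Thus $b_\tau$ lies in a single block or, by (G1), in the cell of a rule of $q$. In the latter case $w_r(b_\tau)\in\{0,-1\}$. So $w_r(b_\tau)\le1$, with equality only if $b_\tau$ lies in block $r$. The claim follows from $b=\mathrm E\,b_\tau$. ∎

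**Lemma 13 (Crossing an edge).** *If $q\to r$ and $(e_q,[r,u])\in H$, then $u\in Z_r$.*

*Proof.* Let $\tau$ be the first time at which $d_t=e_r$. We claim that $b_t$ lies in block $r$ up to and including time $\tau$. Consider a signal at a time $t<\tau$ with $b_t$ in block $r$. If $d_t$ is not a unit vector, (R2) applies. Otherwise $d_t=e_{q'}$ with $q'\ne r$, and $q'\to r$ by Lemma 11. By Lemma 12(b), all children have $w_r\le1$. The mean of $w_r$ is 1, so all of them have $w_r=1$ and lie in block $r$. This proves the claim.

Write $b_\tau=[r,u_\tau]$ and put $\chi(d)=(1+d_r)/2$. Then
$$\chi(e_q)=\tfrac12,\qquad \chi(e_r)=1,\qquad \chi(2e_{q'}-e_r)=0\quad(q'\ne r).$$
We have $\chi(d_\tau)\ge0$, and $\chi(d_\tau)>0$ implies $u_\tau\in Z_r$. This follows from (D1) if $\tau<\infty$ and from (G2) if $\tau=\infty$. By (D2),
$$\mathrm E\,\chi(d_\tau)=\tfrac12,\qquad \mathrm E\bigl[\chi(d_\tau)\,u_\tau\bigr]=\tfrac12u .$$
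So $u$ is the mean of $u_\tau$ under the probability measure with density $2\chi(d_\tau)$. By (D3), $u\in Z_r$. ∎

**Lemma 14 (Balance equation).** *If $(e_q,b)\in H$, then $b$ is a convex combination*
$$b=\sum_{\rho\text{ rule of }q}\lambda_\rho\,c_\rho(u_\rho)+\sum_{q\to r}\nu_r\,[r,v_r]\tag{$\dagger$}$$
*with $u_\rho\in D_\rho$ and $v_r\in Z_r$, where terms of weight zero are omitted. The family $(Z_q)_{q\in V}$ is consistent.*

*Proof.* Let $\tau$ be the first time at which $b_t$ lies in a block other than $q$. We claim that $d_t=e_q$ up to and including time $\tau$. Consider a lottery at a time $t<\tau$ with $d_t=e_q$. If $b_t$ is spread, (R1) applies. Otherwise $b_t$ lies in block $q$. By Lemma 12(a), the coordinates $q'\ne q$ of all children are non-negative. They have mean zero and therefore vanish. This proves the claim.

Thus $(e_q,b_\tau)\in H$, and there are three cases.

- The vector $b_\tau$ lies in a block $r\neq q$. Then $q\to r$ by Lemma 11, and $b_\tau=[r,v]$ with $v\in Z_r$ by Lemma 13.
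- The vector $b_\tau$ is spread. Then $\tau=\infty$, and $b_\tau$ is in the cell of a rule of $q$ by (G1).
- The vector $b_\tau$ lies in block $q$. Then $\tau=\infty$. Every edge promise in (G2) has $q$-coordinate $-1$, so $e_q$ must itself be available. Again $b_\tau$ is in the cell of a rule of $q$.

Apply (D3) to $b=\mathrm E\,b_\tau$, and merge terms using the convexity of the cells and of the sets $Z_r$. This gives $(\dagger)$.

For consistency, let $u\in Z_q$ and take $b=[q,u]$. Let $(r,\alpha)$ be a call of a rule $\rho$ with $\lambda_\rho>0$. By (A1), block $r$ of $(\dagger)$ reads
$$\lambda_\rho\,[r,S_\alpha u_\rho]=\nu_r\,[r,v_r].$$
Comparing masses gives $\nu_r=\lambda_\rho$, so $S_\alpha u_\rho=v_r\in Z_r$. Hence $u_\rho$ passes $\rho$. Block $q$ of $(\dagger)$ shows that $u$ is the convex combination of the points $u_\rho$ with weights $(k_\rho+1)\lambda_\rho$. ∎

*Proof of Theorem 7.* Parts (a) and (b) follow from Lemma 6(a), property (A3) and Lemma 9.

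For (c), suppose that an equilibrium of $\Gamma_T(p_n)$ has a payoff vector $a\ne0$. We may assume $T=\infty$. By Theorem 1 and Lemma 10, $(d,b_{s_n})\in H$ for some $d$. Blocks $q_0$ and $q_1$ of $b_{s_n}$ are non-zero, so $d=e_{q_0}$ by Lemma 11 and (A2). Equation $(\dagger)$ becomes
$$\tfrac12[q_0,\iota(s_n)]+\tfrac12[q_1,\iota(s_n)]=\lambda\bigl(2[q_0,u]-[q_1,u]\bigr)+\nu\,[q_1,v].$$
Block $q_0$ gives $\lambda=\frac14$ and $u=\iota(s_n)$. Block $q_1$ then gives $\nu=\frac34$ and $v=\iota(s_n)$. So $\iota(s_n)\in Z_{q_1}$. The family is consistent by Lemma 14, and Lemma 6(b) with (A3) yields $n\notin\mathit{Rej}$.

Finally, $b_{s_n}$ is spread and has no block of negative mass, so it lies in no cell. By (B), the receiver declines in $\Gamma_0(p_n)$. ∎

## 5 Consequences for conversations, repeated games and hulls

### 5.1 Value and length of conversations

Say that the sender *gains* in $\Gamma_T(p)$ if some equilibrium gives her a positive expected payoff.

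**Corollary 15.** *Let $\Gamma$ be the game of Theorem 7, and let the input be an interior rational prior $p$.*

*(a) The set of $p$ for which the sender gains in $\Gamma_\infty(p)$ is not recursively enumerable. It is not the set of rational points of any semi-algebraic set.*

*(b) It is undecidable whether she gains in $\Gamma_T(p)$ for some finite $T$. No computable function of $p$ bounds the least such $T$.*

*(c) The supremum of her expected equilibrium payoffs cannot be computed with additive error less than 2. This holds both for $T=\infty$ and for the supremum over all finite $T$.*

*(d) There are priors for which she gains in $\Gamma_\infty(p)$ but in no $\Gamma_T(p)$ with $T$ finite. This property is undecidable.*

*Proof.* Let $X_\infty$ be the set of $n$ for which the sender gains in $\Gamma_\infty(p_n)$. Let $X_{\rm fin}$ be the set of $n$ for which she gains in $\Gamma_T(p_n)$ for some finite $T$. By Theorem 7,
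$$\mathit{Acc}\subseteq X_{\rm fin}\subseteq X_\infty=\mathbb N\setminus\mathit{Rej}.$$

(a) The set $\mathit{Rej}$ is recursively enumerable and undecidable, so $X_\infty$ is not recursively enumerable. A semi-algebraic set meets the polynomial curve $s\mapsto\pi(b_s)$ in finitely many points and arcs. Since $s_n$ is strictly decreasing, $X_\infty$ would then be finite or cofinite.

(b) The set $X_{\rm fin}$ separates $\mathit{Acc}$ from $\mathit{Rej}$ and is therefore undecidable. For given finite $T$, gaining is expressed by a sentence of real arithmetic and is decidable. So a computable bound on $T$ would decide $X_{\rm fin}$.

(c) Both suprema are at least 4 for $n\in\mathit{Acc}$ and equal 0 for $n\in\mathit{Rej}$. An approximation would separate the two sets.

(d) By the argument for (b), $X_{\rm fin}$ is recursively enumerable. If $X_\infty\setminus X_{\rm fin}$ were decidable, and in particular if it were empty, then $X_\infty$ would be recursively enumerable. ∎

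### 5.2 Repeated games with lack of information on one side

In the model of [3,9], a type is drawn once and shown to one of two players. The corresponding bimatrix game is then played infinitely often. Actions are observed, payoffs are not, and the players evaluate long-run averages.

**Theorem 16.** *There is a fixed game of this kind for which the set of interior rational priors admitting an equilibrium with positive expected payoff for the informed player is not recursively enumerable. Her best equilibrium payoff cannot be computed with additive error less than 2.*

*Proof sketch.* Take $\Gamma$ as the stage game, giving the sender two actions that do not affect payoffs. Hart's characterization then reduces to the di-span studied in Section 4. See Appendix B. ∎

### 5.3 Bi-convex hulls of finite sets

The *bi-convex hull* of $F\subseteq\mathbb R^m\times\mathbb R^{m'}$ is its smallest superset whose sections in both components are convex [1].

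**Corollary 17.** *There is a finite set $F$ of rational points such that membership of a rational point in the bi-convex hull of $F$ is undecidable. So is membership in $\operatorname{dsp}(F)$.*

*Proof.* Let $F$ consist of the pairs $(d(o),v)$, where $o$ is an offer and $v$ is a vertex of $C_o$. Its bi-convex hull contains every set $\{d(o)\}\times C_o$. By (D1), the hull is contained in $\operatorname{dsp}(F)$, which is contained in $H$.

If $n\in\mathit{Acc}$, backward induction on the finite tree of Appendix A.1 puts $(e_{q_0},b_{s_n})$ in the hull. If $n\in\mathit{Rej}$, the proof of Theorem 7(c) shows that this point is not in $H$. ∎

## 6 Conclusion

The characterizations of Hart and of Aumann and Hart cannot be made effective, even approximately and even for one fixed game. The proof combines two constraints on conversations. Bilinear identities confine a conversation to the control graph of a program, and the probability-raising inequality confines it to a single computation.

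*Nearly type-independent preferences.* If the sender's payoff does not depend on her type, long conversations give her no more than a single message does [12]. Our construction works unchanged when the constant 4 is replaced by any integer $L\ge4$. After division by $L$, all sender payoffs are within $2/L$ of a type-independent function with values 0 and 1. Undecidability thus occurs arbitrarily close to that case.

*Limits of the construction.* The number of types is fixed but large, since it depends on the machine $\mathcal M$. The construction also uses exact ties in the receiver's payoffs. It makes no claim about generic games or about approximate equilibria.

*Future directions* include the least number of types for which undecidability holds, and in particular the case of two types. It would also be interesting to know in which dimensions hulls of finite sets remain computable. For separate convexity, where each step changes one real coordinate, the functional hull is computable [13].

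## References

1. Aumann, R.J., Hart, S.: Bi-convexity and bi-martingales. Israel Journal of Mathematics 54, 159–180 (1986)
2. Aumann, R.J., Hart, S.: Long cheap talk. Econometrica 71, 1619–1660 (2003)
3. Aumann, R.J., Maschler, M., with Stearns, R.E.: Repeated Games with Incomplete Information. MIT Press (1995)
4. Babichenko, Y., Talgam-Cohen, I., Xu, H., Zabarnyi, K.: Algorithmic cheap talk. In: EC 2024
5. Baier, C., Funke, F., Piribauer, J., Ziemek, R.: On probability-raising causality in Markov decision processes. In: FoSSaCS 2022. Extended version: arXiv:2201.08768
6. Crawford, V.P., Sobel, J.: Strategic information transmission. Econometrica 50, 1431–1451 (1982)
7. Forges, F.: Correlated equilibria in a class of repeated games with incomplete information. International Journal of Game Theory 14 (1985)
8. Forges, F.: Equilibria with communication in a job market example. Quarterly Journal of Economics 105, 375–398 (1990)
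9. Hart, S.: Nonzero-sum two-person repeated games with incomplete information. Mathematics of Operations Research 10, 117–153 (1985)
10. Krishna, V., Morgan, J.: The art of conversation: eliciting information from experts through multi-stage communication. Journal of Economic Theory 117, 147–179 (2004)
11. Kushilevitz, E., Nisan, N.: Communication Complexity. Cambridge University Press (1997)
12. Lipnowski, E., Ravid, D.: Cheap talk with transparent motives. Econometrica 88, 1631–1660 (2020)
13. Matoušek, J., Plecháč, P.: On functional separately convex hulls. Discrete & Computational Geometry 19, 105–130 (1998)
14. Minsky, M.L.: Computation: Finite and Infinite Machines. Prentice-Hall (1967)
15. Monniaux, D.: On the decidability of the existence of polyhedral invariants in transition systems. Acta Informatica 56 (2019). arXiv:1709.04382
16. Reichenbach, H.: The Direction of Time. University of California Press (1956)
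17. Ummels, M., Wojtczak, D.: The complexity of Nash equilibria in stochastic multiplayer games. Logical Methods in Computer Science 7(3) (2011)

## A Omitted proofs of Section 4

### A.1 Proof of Lemma 9

**The tree.** We build a tree of pairs $(d,b)$ from the derivation. Its root is $(e_{q_0},b_s)$. A signal leads from the root to $(e_{q_0},c_{\rho_0}(\iota(s)))$ with probability $\frac14$, and to $(e_{q_0},[q_1,\iota(s)])$ with probability $\frac34$. The first child is final and carries the offer $\rho_0$. The tree continues as follows.

- At $(e_q,[r,\iota(s')])$ with $q\to r$, a fair lottery leads to $(2e_q-e_r,[r,\iota(s')])$ or to $(e_r,[r,\iota(s')])$. The first child is final and carries the edge offer $q\to r$.
- At $(e_q,[q,\iota(s')])$, let $\rho$ be the rule at the corresponding vertex of the derivation. A signal leads to $k_\rho+1$ equally likely children. One is $(e_q,c_\rho(\iota(s')))$, which is final and carries the offer $\rho$. The others are $(e_q,[r,\iota(\alpha s')])$ for the calls $(r,\alpha)$ of $\rho$.

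Each label is the mean of its children's labels. Every final vertex with offer $o$ has its label in $\{d(o)\}\times C_o$, and all beliefs $\pi(b)$ in the tree are interior. Signals and lotteries alternate, and each lottery ends the path with probability $\frac12$. The tree is finite if the derivation is finite. Repeating final labels forever makes it a dimartingale.

**The strategies.** Fix a surjection from messages to bits. A player sends a bit by choosing a uniformly random message that represents it.

Suppose a signal splits the belief $p$ into beliefs $p_i$ with probabilities $\lambda_i$. Type $k$ selects child $i$ with probability $\lambda_ip_i^k/p^k$, so that the posterior becomes $p_i$. There are at most three children. Fix a surjection from pairs of bits to children. The sender announces her choice in two rounds, using a uniformly random pair that represents it. The receiver's messages in these rounds are uniform and ignored.

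At a lottery both players send uniform bits, and the sum modulo 2 selects the child.

At a final vertex the receiver commits to a best reply containing its offer, which exists by (B). Later messages are uniform and ignored. If no final vertex is reached, he declines.

**Incentives.** Neither player can unilaterally bias a lottery. Hence a final vertex is reached almost surely, also after any unilateral deviation.

Under every strategy of the sender, $d$ is constant at signals and is a fair bet at lotteries. By bounded convergence, the expected final promise is $e_{q_0}$. So type $(q,i)$ gets $4+(e_{q_0})_q\ge4$ whatever she does.

The receiver's messages do not affect the joint distribution of the type and the path through the tree. Given that path, the transcript contains no further information about the type. His final action is therefore optimal, and no deviation helps him. If the tree is finite, the strategies need only a bounded number of rounds. ∎

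### A.2 Proof of Lemma 10

Let $(a_t,p_t)$ be a dimartingale that starts at $(a,\pi(b))$ and has its limit in $G_\Gamma$. All cells are mapped into the interior of $\Delta(K)$. By (B), each $(a',p')\in G_\Gamma$ is therefore of one of two kinds:

1. The belief $p'$ is interior, and $a'=A(y)$ for a best reply $y$.
2. The belief $p'$ is not interior, $a'\ge0$, and $a'^k=0$ whenever $p'^k>0$.

An offer pays every type between 3 and 6, and declining pays every type 0. So both kinds satisfy $a'\ge0$ and $p'^k(2a'^l-a'^k)\ge0$ for all $k,l\in K$. By (D2), these inequalities hold at every vertex. In particular,
$$p_t\text{ interior}\quad\Longrightarrow\quad a_t^k\le2a_t^l\ \text{ for all }k,l.\tag{1}$$

**Step 1: at every vertex, $a_t=0$ or $p_t$ is interior.** This holds at the root. If $a_t=0$, all children have first component 0, by non-negativity. Now let $p_t$ be interior and $a_t\ne0$. By (1), all entries of $a_t$ are positive. A lottery keeps $p_t$ interior.

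Suppose a signal has a child $(a_t,p')$ with $p'$ not interior. A zero entry of $p'$ stays zero, so the limits below this child are of the second kind. They satisfy $p_\infty\cdot a_\infty=0$. Then (D2) gives $p'\cdot a_t=0$, contradicting the positivity of $a_t$.

**Step 2: the limit is an actual payoff.** By Step 1 and (1), the inequalities $a_t^k\le2a_t^l$ hold at every vertex, and hence in the limit. A limit of the second kind has a zero entry in $a_\infty$, so $a_\infty=0$. Thus almost surely $a_\infty=A(y)$ for a best reply $y$ to $p_\infty$.

**Step 3: conditioning.** Define linear maps on $\mathbb R^K$ by
$$m(a)=\frac{\sum_{q\in V}a^{(q,0)}}{4|V|+1},\qquad \theta_q(a)=a^{(q,0)}-4m(a).$$
On the sender's payoff vector for an offer $o$, they take the values $m=1$ and $\theta=d(o)$. On the payoff vector for declining, they vanish. By Step 2, $m(a_\infty)\in[0,1]$. If $m(a_\infty)=0$, then $a_\infty=0$. If $m(a_\infty)>0$, then
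$$\left(\frac{\theta(a_\infty)}{m(a_\infty)},\ \pi^{-1}(p_\infty)\right)\in G^\circ.\tag{2}$$
Since $a=\mathrm E\,a_\infty\neq0$, we have $m(a)>0$.

Delete all vertices with $m(a_t)=0$, together with their subtrees. Multiply each remaining transition probability by $m(a_{t+1})/m(a_t)$, and relabel each vertex by
$$\bigl(\theta(a_t)/m(a_t),\ \pi^{-1}(p_t)\bigr).$$
The new probabilities sum to 1 because $m(a_t)$ is a martingale. At a signal, the probabilities are unchanged and the first component is constant. At a lottery, the second component is constant. The first component keeps its mean there, because $\theta(a_t)$ is a martingale that vanishes at deleted vertices. The new labels are bounded, since the first component is a weighted mean of promises.

We have obtained a dimartingale whose root has second component $b$. Its path measure has density $m(a_\infty)/m(a)$ with respect to the old one. So $m(a_\infty)>0$ almost surely, and by (2) the limit lies in $G^\circ$. ∎

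## B Omitted proof of Section 5

We first state Hart's theorem [9]. Let the players have finite action sets $I$ and $J$, each of size at least two. Let the payoff vectors $A(i,j),B(i,j)\in\mathbb R^K$ have entries of absolute value at most $R$. Write $\operatorname{val}_1(p)$ for the informed player's value in the zero-sum game with her payoffs $p\cdot A$. Write $\operatorname{val}_2(p)$ for the other player's value in the zero-sum game with his payoffs $p\cdot B$.

Let $G_{\rm H}$ consist of the triples $(a,\beta,p)\in[-R,R]^K\times[-R,R]\times\Delta(K)$ such that:

1. $p'\cdot a\ge\operatorname{val}_1(p')$ for all $p'\in\Delta(K)$;
2. $\beta$ is at least the value at $p$ of the largest convex function below $\operatorname{val}_2$;
3. some distribution $z$ on $I\times J$ satisfies $a\ge A(z)$, $p\cdot a=p\cdot A(z)$ and $\beta=p\cdot B(z)$.

For interior $p$, the pair $(a,\beta)$ is an equilibrium payoff if and only if $(a,\beta,p)$ is the initial value of a bounded martingale on finite $\sigma$-fields that converges almost surely to a point of $G_{\rm H}$ and in which every step keeps either $a$ or $p$ fixed.

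*Proof of Theorem 16.* Use the payoffs of $\Gamma$, independently of $i\in I=\{0,1\}$. All sender payoffs are non-negative and the receiver can decline. So $\operatorname{val}_1=0$, and condition 1 follows from condition 3.

The function $\operatorname{val}_2(p)=\max_jp\cdot B(j)$ is convex. Conditions 2 and 3 therefore force the marginal of $z$ on $J$ to be a best reply to $p$. Hence $G_{\rm H}$ consists of the triples $(a,\operatorname{val}_2(p),p)$ with $(a,p)\in G_\Gamma$ and $a\in[-R,R]^K$.

If the repeated game with prior $p_n$ has an equilibrium with $a\ne0$, then $(a,p_n)\in\operatorname{dsp}(G_\Gamma)$. Lemma 10 and the proof of Theorem 7(c) give $n\notin\mathit{Rej}$.

Conversely, let $n\notin\mathit{Rej}$. Take the dimartingale of Appendix A.1, written in terms of payoffs and beliefs, and insert idle steps so that signals and lotteries occur at fixed times. Add as a third component the conditional expectation of $\operatorname{val}_2(p_\infty)$. This martingale satisfies Hart's conditions, so there is an equilibrium in which every type gets at least 4.

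The informed player's best equilibrium payoff at $p_n$ is thus 0 if $n\in\mathit{Rej}$ and at least 4 otherwise. Both claims follow. ∎
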